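# Failure of the Bethe–Sommerfeld conjecture for smooth periodic media in dimensions $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we construct a positive periodic function $w\in C^\infty(\mathbb R^d)$ such that the spectrum of $-w^{-1}\Delta$ has infinitely many gaps. The same follows for a uniformly elliptic operator $-\operatorname{div}A\nabla$ with smooth periodic coefficients. Thus the Bethe–Sommerfeld conjecture, which holds for smooth periodic perturbations of $-\Delta$ of any order below two, is false for differential perturbations of order two.

## 1. Introduction

The spectrum of a periodic elliptic operator in $\mathbb R^d$ is a union of bands. The Bethe–Sommerfeld conjecture predicts that for $d\ge2$ the high bands overlap, so that only finitely many gaps remain. For $-\Delta+V$ this was proved in [PoS], [DT] for $d=2$, in [Sk] for $d=3$, in [HM] for $d=4$, and in [P] for all $d$ and smooth $V$. Parnovski and Sobolev [PS] proved it for $(-\Delta)^m+B$, where $B$ is any smooth periodic perturbation of order less than $2m$.

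These results leave out operators with variable leading coefficients, which describe acoustic and optical media. The question is raised for them in [K1, Conjecture 7.8] and [K2, §6.1.3], and a separable case is settled positively in [V]. Finitely many gaps can be opened in many ways, see [DH], [FK], [Po], [ST]. Recently Ammari, Gao and Qiu [AGQ] obtained infinitely many gaps for planar operators with bounded measurable coefficients, and announced the same for the Maxwell operator. They insert ever faster oscillations of fixed amplitude, and they conjecture that continuity of the coefficients restores finiteness.

We show that for scalar operators in dimension three and higher even infinite smoothness does not restore it, see Theorem 2.1.

In a smooth medium the structure at the scale of the wavelength $l^{-1}$ has amplitude $O(l^{-\infty})$, so it can act only through a resonance. Our resonator is an almost complete round sphere in each period cell, the geometry used in [ST]. Most spherical harmonics of degree $l$ are exponentially accurate quasimodes there. We tune them by a very small perturbation, so that the sphere imposes a prescribed boundary condition on the surrounding waves, and we choose this condition to forbid Bloch waves. That resonators create gaps is a familiar principle, see [SA]. Here two difficulties arise.

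First, the tuning requires control of a matrix with about $l^{2d-2}$ entries, whereas the products of two spherical harmonics span a space of dimension only about $l^d$. We construct an almost invisible background potential, called a *gate*, in whose presence these products become independent, with constant $e^{Cl}$. This is a quantitative form of the strong Arnold hypothesis of [CdV]. The construction is recursive. Its building blocks are radial shells with vanishing scattering coefficients, an idea that we take from [AKLL].

Second, the perturbation which opens one gap destroys the degeneracy at all much higher energies. We therefore confine every perturbation to a very sparse family of balls, and at each later energy we cloak these balls by further gates.

Section 2 states the result. Section 3 collects local estimates, and Section 4 constructs the gates. The cloaking is done in Section 5. Section 6 shows that any boundary condition can be imitated, and Section 7 finds one that produces a gap. The proof is completed in Section 8.

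## 2. Periodic operators. Main result

### 2.1. Main result

Let $w$ be a smooth positive $\mathbb Z^d$-periodic function, and let $H_w=-w^{-1}\Delta$ act in $L^2(\mathbb R^d,w\,dx)$. By Floquet theory, $\lambda\in\sigma(H_w)$ if and only if $-\Delta u=\lambda wu$ has a non-zero *Bloch solution*. This means that $u(x+\mathbf n)=e^{i\mathbf k\cdot\mathbf n}u(x)$ for some $\mathbf k\in\mathbb R^d$ and all $\mathbf n\in\mathbb Z^d$.

**Theorem 2.1.** *Let $d\ge3$. There is a positive $\mathbb Z^d$-periodic $w\in C^\infty(\mathbb R^d)$ such that $\sigma(H_w)$ has infinitely many gaps.*

By Moser's theorem [M], a diffeomorphism of the torus isotopic to the identity turns $w\,dx$ into a constant multiple of $dx$. This gives the following consequence.

**Theorem 2.2.** *Let $d\ge3$. There is a smooth, periodic, real, positive definite matrix $A(x)$ such that the spectrum of $-\operatorname{div}A\nabla$ in $L^2(\mathbb R^d)$ has infinitely many gaps.*

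Taking powers, we see that for every integer $m\ge1$ the restriction on the order in [PS] is necessary, even for differential operators. Our $w$ has large contrast. We make no claim about generic or real-analytic coefficients.

### 2.2. The resonator

Let $\eta>0$ be small. Let $w_0$ be smooth, periodic, and radial in the cube $\mathcal O=[-\frac12,\frac12]^d$, with
$$w_0=4\eta^2(\eta^2+|x|^2)^{-2}\quad(|x|\le\tfrac18),\qquad w_0=\eta^2\quad(|x|\ge\tfrac14),$$
and $c\eta^2\le w_0\le C\eta^2$ in between. With the metric $w_0dx^2$, the ball $|x|<\frac18$ is the unit sphere $\mathbb S=\mathbb S^d$ without a cap of radius $O(\eta)$ about the south pole.

We seek $w=w_0(1+p)$, with $p$ supported in this ball and extended periodically. There the substitution $u=w_0^{(d-2)/4}v$ turns $-\Delta u=\lambda wu$ into
$$\big(-\Delta_{\mathbb S}+\tfrac{d(d-2)}4\big)v=\lambda(1+p)v .$$
For a large integer $l$ put
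$$E=l(l+d-1),\qquad \lambda_l=E+\tfrac{d(d-2)}4,\qquad P=-\Delta_{\mathbb S}-E,\qquad\mathcal H=\ker P .$$
At $\lambda=\lambda_l$ the equation reads $(P+V)v=0$ with $V=-\lambda_lp$.

### 2.3. Some notational conventions

A *solution* means a local solution of $Pu=0$. Functions other than Bloch solutions are real, and a *form* is a real symmetric bilinear form. We write $|u|_\Omega$ and $\|u\|_\Omega$ for the supremum and $L^2$ norms, and $tB$ for the concentric dilate of a ball $B$. The *degree* of a function about a given centre refers to its expansion in spherical harmonics of the angular variable.

Constants $C,c$ depend only on $d$, unless stated otherwise. We write $X\preceq Y$ if $X\le l^CY$ for all large $l$.

## 3. Properties of local solutions

We rescale a ball of radius $s\le10^{-3}$ on $\mathbb S$ to a *unit ball* $B$. The curvature becomes $\kappa=s^2$, and $E$ and all potentials are multiplied by $s^2$. In Sections 3 and 4 we assume that $E\le n^2$ in these units. The estimates of this section also hold for $\kappa=0$.

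### 3.1. Multipoles

If $u$ is a solution in $B$, then $ue^{\sqrt Et}$ is harmonic in one more variable. Hence $u$ extends holomorphically to a fixed complex neighbourhood of $\frac12B$, with bound $C^n|u|_B$.

In polar coordinates $u=\sum f_m(r)u_m(\omega)$, where $u_m$ is a spherical harmonic of degree $m$ and $f_m=r^m(1+O(r^2))$. Let $\Pi_k$ be the truncation to $m\le k$, and $\mathcal S_k$ its range. A superscript indicates the centre. The function $\Pi_ku$ depends only on the $k$-jet of $u$ at the centre, and
$$|f_m|\le(Cr)^m,\qquad |u_m|\le C^{n+m}|u|_B,\qquad|u-\Pi_ku|_{\theta B}\le C^{n+k}\theta^{k+1}|u|_B\quad(\theta\le\tfrac12).\tag{3.1}$$

Let $G(x,y)$ be the fundamental solution of $P$ which depends only on $r=\operatorname{dist}(x,y)$ and vanishes at $r=(10\sqrt E)^{-1}$. The radial equation gives $|G|\le C(r^{2-d}+n^{d-2})$. So the operator $G$ has norm at most $Cn^d$ on $L^2(B)$ and on $L^\infty(B)$.

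Outside a centred ball containing $\operatorname{supp}\phi$, the function $G\phi$ is a sum of *singular* multipoles $g_m(r)Y_m(\omega)$. Their coefficients are the integrals of $\phi$ against the regular multipoles $f_mY_m$. By (3.1) and the Wronskian identity,
$$C^{-n-m}s^{2-d-m}\le\max_{s\le r\le1.2s}|g_m(r)|\le C^{n+m}s^{2-d-m}.\tag{3.2}$$

### 3.2. Propagation of smallness

We use the following theorem of Logunov and Malinnikova [LM, Theorem 2.1]. Let $\operatorname{div}A\nabla U=0$ in a domain $\Omega$, with $A$ uniformly elliptic and Lipschitz. Let $F\subset\Omega'\Subset\Omega$ have measure at least $c$. Then $|U|_{\Omega'}\le C|U|_F^\vartheta|U|_\Omega^{1-\vartheta}$, where $C$ and $\vartheta>0$ depend only on the domains, on $c$ and on the bounds for $A$.

Suppose that $(P+V)u=f$ and $\|V/E\|_{C^1}\le\frac23$. Apply the theorem to $ue^{\sqrt Et}$ and the operator $\Delta+(1-V/E)\partial_t^2$, after removing the right-hand side by a Dirichlet problem. This gives
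$$\|u\|_{\Omega'}\le C^n\big(\|u\|_F+\|f\|_\Omega\big)^\vartheta\big(\|u\|_\Omega+\|f\|_\Omega\big)^{1-\vartheta}.\tag{3.3}$$
The doubling inequality [LM, §2.3] gives in the same way, for solutions,
$$|u|_{2B}\le e^n|u|_B\ \Longrightarrow\ |u|_{B(y,\theta)}\ge\theta^{Cn}|u|_{2B}\qquad(y\in B,\ \theta\le\tfrac12).\tag{3.4}$$

Let $u$ be a solution of degree $O(n)$ in a punctured ball. By Gronwall's inequality its suprema over two fixed annuli agree up to a factor $C^n$. By (3.3), either annulus may be replaced by a fixed ball away from the centre.

### 3.3. Scattering forms

For a potential $V$ put
$$\tilde u=(I+GV)^{-1}u,\qquad T_V=V(I+GV)^{-1},\qquad T_V(u,v)=\int V\tilde uv .$$
The form $T_V$ is symmetric. Its derivative with respect to $V$ in the direction $W$ is $\int W\tilde u\tilde v$. If $\|GV\|\le\frac12$, its second derivative in the supremum norm is at most $Cn^d$.

We solve equations for $V$ by Newton's method, in the following form. Suppose that $d\Phi(0)$ has a right inverse of norm $\Lambda$, that $\|d^2\Phi\|\le L$ in the ball of radius $2\Lambda|\Phi(0)|$, and that $4L\Lambda^2|\Phi(0)|\le1$. Then $\Phi$ has a zero in this ball, at which $d\Phi$ has a right inverse of norm at most $2\Lambda$.

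### 3.4. Radial potentials

Let $\mathcal C\subset[1,2]$ be the middle-thirds Cantor set.

**Lemma 3.1.** *Let $D\ge n$, $s\le c$, and $|\sigma_m|\le s^{2m}$ for $0\le m\le D$. There is a smooth radial $U$, supported where $\operatorname{dist}(r/s,\mathcal C)\le(10D)^{-1}$, with $|\partial^\alpha U|\le C^Ds^{-d}(D^3/s)^{|\alpha|}$ for $|\alpha|\le D$, such that for all solutions bounded by $1$ in $B$,*
$$\Big|\int Uuv-\sum\sigma_m\langle u_m,v_m\rangle\Big|\le C^Ds^{2D},\qquad\Big|GUu-\sum\sigma_mg_mu_m\Big|\le C^Ds^{D-d}\quad(3s\le r\le2).$$

*Proof.* Put $\mathrm{ct}=\sqrt\kappa\cot(\sqrt\kappa r)$ and $e_m=(E-\kappa m(m+d-1))/(2m+d)$. The standard recurrences are
$$f_m'-m\,\mathrm{ct}\,f_m=-e_mf_{m+1},\qquad f_m'+(m+d-2)\,\mathrm{ct}\,f_m=(2m+d-2)f_{m-1}.$$
Squaring them and using the radial equation, we get
$$\tfrac12\Delta f_m^2=m(2m+d-2)f_{m-1}^2+\big(\kappa m(m+d-2)-E\big)f_m^2+\tfrac{m+d-2}{2m+d-2}\,e_m^2f_{m+1}^2 .$$

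Expand an even power series formally as $F=\sum\ell_m(F)f_m^2$. The identity expresses $\ell_{m+1}(F)$ through $\ell_m(\Delta F)$, $\ell_m(F)$ and $\ell_{m-1}(F)$. Apply Cauchy's estimate on discs whose radii differ by $s/2D$. By induction,
$$|\ell_m(F)|\le\frac{(CD/s)^{2m}}{m!^2}\sup_{|r|\le s}|F|\le C^Ds^{-2m}\sup_{|r|\le s}|F|,\qquad m\le D,$$
where $r$ is complex. Thus $\ell=\sum\sigma_m\ell_m$, extended by zero to odd functions, has norm at most $C^D$. It depends only on the Taylor polynomial of degree $2D$.

Let $\psi$ be an even mollifier of Gevrey class 2, supported in $|r|\le s/10D$. For a polynomial $F$ of degree at most $2D$,
$$\sup_{|r|\le s}|F|\le2\sup_{|r|\le s}|F*\psi|\le C^D\sup_{s\mathcal C}|F*\psi| .$$
The first step is Bernstein's inequality. The second is the Bernstein–Walsh inequality, which applies since $\mathcal C$ has positive capacity. By the Hahn–Banach theorem, $\ell$ is represented on these polynomials by $\mu*\psi$, where $\mu$ is a signed measure on $s\mathcal C$ of mass at most $C^D$. Let $U$ be $\mu*\psi$ divided by the polar volume factor.

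Now take $F=\int uv\,d\omega=\sum\langle u_m,v_m\rangle f_m^2$ and bound its Taylor remainder. This gives the first estimate. For the second, replace $u$ by $\Pi_Du$, which costs $C^Ds^{D-d}$. By radial symmetry $G(x,\cdot)$ can then be replaced by $\Pi_DG(x,\cdot)$. The latter is at most $C^Ds^{-D-d}$ in $B$, and the first estimate applies. ∎

## 4. Gates

A *gate of order $n$ and cost $\Lambda$* in a unit ball $B$ consists of a potential $V\in C_0^\infty(B)$ with $|V|\le n^{-2d}$ and a finite-dimensional space $\mathcal W\subset C_0^\infty(B)$, such that:

- $T_V=0$ on $\mathcal S_n\times\mathcal S_n$;
- every form $Q$ on $\mathcal S_n$ equals $\int W_Q\tilde u\tilde v$, where $W_Q\in\mathcal W$ is linear in $Q$ and $|W_Q|\le\Lambda\|Q\|$.

Norms of forms refer to $|\cdot|_B$. The *support* of the gate is the union of the supports of $V$ and of the elements of $\mathcal W$.

Consider a compact set depending on a large parameter. We call it *sparse* if, for all $\gamma,\delta>0$, it is eventually covered by finitely many balls $B(x_i,r_i)$ which have disjoint enlargements $B(x_i,R_i)$ with
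$$\sum(R_i+r_i/R_i)^\gamma<\delta .$$
We call it *thin* if, for each $R\in(0,1)$, it is eventually covered by $CR^{1/3-d}$ balls of radius $R$.

**Theorem 4.1.** *There is $C_0=C_0(d)$ with the following property. For each $j$ and all large $n$, every unit ball with $E\le n^2$ carries a gate of order $n$ with sparse and thin support, such that $\|V\|_{C^j}\le e^{-n^{0.4}}$ and $\|W_Q\|_{C^j}\le e^{C_0n}\|Q\|$.*

### 4.1. The recursive step

By (3.1) and (3.4) there is an integer $A=A(d)$ such that $|u|_B\le C^n|\Pi^c_{An}u|_B$ for all $u\in\mathcal S_n$ and $c\in\frac12B$. For small $\tau>0$ put
$$\nu=An,\quad\epsilon=\tau^\nu,\quad k=\lceil n/K\rceil,\quad k_1=(d+11)k,\quad n'=1200k_1,\quad\varrho=\epsilon^{1/(3k_1)} .$$
Fix $K=K(d)$ so large that $n'\le n/1600$ and $\varrho\le\tau^{10}$ whenever $n\ge K$. Then
$$\varrho^{-2k_1-d}\le\epsilon^{-1},\qquad(\varrho/\tau^2)^{n'}\le\epsilon^{200}.\tag{4.1}$$

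**Lemma 4.2.** *Let $n\ge K$ and $\tau\le\tau_0(d)$. Suppose that every ball of radius $\varrho$ in $B$ carries, in its own units, a gate of order $n'$ and cost $\epsilon^{-1}$, whose potential in the units of $B$ is at most $\frac12n^{-2d}$. Then $B$ carries a gate of order $n$ and cost $\epsilon^{-40}$, built from at most $J=J(d)$ small gates. Its space $\mathcal W$ is the sum of their spaces. Its potential is the sum of their potentials, of the function $\epsilon^{20}V_1$ defined below, and of an element of $\mathcal W$ bounded by $\epsilon^{26}$.*

*Proof.* In this proof $O(X)$ means a bound $C^nX$, with $C$ independent of $n$ and $\tau$. Since $k\ge n/K$, the factor $\tau^k$ absorbs $C^n$ when $\tau_0$ is small. We take $u,v\in\mathcal S_n$ and a form $Q$, all of norm at most one.

A *jet form* of order $q$ at $x$ is a form depending only on $q$-jets at $x$. Its norm refers to $|\cdot|_{B(x,1)}$.

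*Step I. Splitting $Q$.* Let $c$ run over an $h$-net of $\frac12B$, whose points we call *centres*. On $B(c,h)$ we have $|u-\Pi_k^cu|\le C^nh^k|u|_B$, whereas $|u|_{B/2}\ge C^{-n}|u|_B$. So for a small $h=h(d)$ the map $u\mapsto(\Pi_k^cu)_c$ has a left inverse of norm $O(1)$. Therefore
$$Q(u,v)=\sum_c\big[Q_c(\Pi_k^cv,\Pi_\nu^cu)+Q_c(\Pi_k^cu,\Pi_\nu^cv)\big]$$
with bilinear maps $Q_c=O(1)$. Let $Q'$ be the same sum with $\Pi_\nu^c-\Pi_{4k}^c$ in place of $\Pi^c_\nu$. Then $Q-Q'$ is a sum of jet forms of order $4k$ at the centres.

*Step II. Invisible shells.* At each centre apply Lemma 3.1, after dividing by a suitable constant, with $D=200\nu$ and
$$\sigma_m=\tau^{2m+2d-4}\quad(4k<m\le\nu),\qquad\sigma_m=0\ \text{ otherwise}.$$
Do this once with $s=\tau^2$ and once with $s=\tau$. We get potentials $U^{\rm in}=O(\epsilon^{-3})$ and $U^{\rm out}=O(\tau^{d-4})$. Put
$$V_0=\sum_c(U^{\rm in}-U^{\rm out}),\qquad z_u=GV_0u .$$
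Then $\int V_0uv=O(\epsilon^{150})$. The field of each pair of shells is $O(\epsilon^{150})$ at distances at least $3\tau$ from its centre. Between the shells, for $3\tau^2\le r\le9\tau^2$,
$$z_u=Zu+z_u'+O(\epsilon^{150}),\qquad Zu=\sum\sigma_mg_mu_m=O(1),\tag{4.2}$$
where $z'_u=O(\tau)$ is a solution in $B(c,\tau/2)$.

*Step III. Moving jet forms.* Take $\lceil D/k\rceil$ equally spaced nodes in $[5\tau,6\tau]$, and form their $d$-fold product in normal coordinates at $c$. This is a bounded number of *outer points*. We claim that a jet form of order $q\le11k$ and norm one at a point of $B(c,3\tau)$ equals, on $\mathcal S_n$ and up to $O(\epsilon^{200})$, a sum of jet forms of order $k_1$ and norm $O(1)$ at the outer points.

Let $\gamma_z$ be an analytic family of isometries with $\gamma_z(c)=\exp_cz$. The given form is a value of the function $\Phi(z)=F_0(u\circ\gamma_z,v\circ\gamma_z)$, where $F_0$ is a jet form at $c$. This function is holomorphic and $O(1)$ in a fixed polydisc. Apply Hermite interpolation of multiplicity $k$ in each variable. The error is $O(\tau^D)$, and the coefficients of the data $\partial^\alpha\Phi/\alpha!$ are $O(1)$. These data are jet forms of order at most $q+dk$ and norm $O(1)$. This proves the claim.

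*Step IV. Reading the field between the shells.* The operator
$$L=\prod_{m=0}^{4k}k^{-2}\big(\Delta_\omega+m(m+d-2)\big)$$
about $c$ maps solutions to solutions. It annihilates the degrees $m\le4k$, and it multiplies the degrees $4k<m\le\nu$ by factors of modulus between $C^{-n}$ and $C^n$.

Choose an $h'\tau^2$-net of *inner points* $x_i$ in the annulus $5\tau^2\le r\le6\tau^2$. For a solution $z$ near $x_i$ put
$$\mathsf A_iz=\Pi_k^c\Pi_{2k}^{x_i}z,\qquad\mathsf B_iz=\Pi_k^{x_i}Lz .$$
We measure $\mathsf A_iz$ in $B$, and $\mathsf B_iz$ in $B(x_i,\tau^2)$. By (3.1) and Cauchy's estimates:

- $\mathsf A_iz=O(\tau^{-2k})$ and $\mathsf B_iz=O(1)$ if $|z|\le1$ in $B(x_i,\tau^2)$;
- $\mathsf A_iv=\Pi_k^cv+O(\tau^{2k+1})$;
- $\mathsf B_iz=O(\tau^{4k+1})$ if $z$ is a solution bounded by $1$ in $B(c,\tau/2)$.

By (3.2) and the net argument of Step I, for a small $h'=h'(d)$ we can recover $(\Pi^c_\nu-\Pi^c_{4k})u$ from $(\mathsf B_iZu)_i$ by a linear map of norm $O(1)$. Hence there are bilinear maps $q_i=O(1)$ with
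$$\sum_iq_i(\,\cdot\,,\mathsf B_iZu)=Q_c\big(\,\cdot\,,(\Pi^c_\nu-\Pi^c_{4k})u\big).$$

Sum the jet forms $q_i(\mathsf A_iv,\mathsf B_iu)+q_i(\mathsf A_iu,\mathsf B_iv)$ over all centres and inner points, and subtract their counterparts from Step III. Call the result $F$. By (4.2), the three estimates above, and the smallness of $z_u$ at the outer points,
$$F(u,v)=O(\epsilon^{100}),\qquad F(z_u,v)+F(u,z_v)=Q'(u,v)+O(\tau^{2k+1}).\tag{4.3}$$

*Step V. Discretizing the shells.* Let $\beta\ge0$ be $\mathbb Z^d$-periodic with mean one, made of standard bumps of radius $e^{-\sqrt n}$. In normal coordinates at each centre put
$$V_1=V_0\,\beta(\Theta x),\qquad\Theta=n^3\tau^{-C},$$
with a large $C$. Using a Gevrey cut-off at distance $\epsilon^{200/k}\ge\tau^{200AK}$, split $G$ into a near part and a far part.

Expand $\beta$ in a Fourier series and integrate by parts $n$ times. This shows that replacing $V_1$ by $V_0$ costs $O(\epsilon^{150})$ in each of the following:

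- the integral $\int V_1uv$;
- the function $GV_1u$, within distance $\tau^2$ of the inner and outer points;
- the far part of $\langle V_1v,GV_1u\rangle$.

In the near part of the last expression, for $V_1$ or for $V_0$, we may replace $u(y)$ by $\Pi_k^xu(y)$, with error $O(\epsilon^{150})$. After symmetrization, the near parts are then integrals over $x$ of jet forms of order $k$.

It remains to consider $\langle V_0v,GV_0u\rangle$. The terms involving two different centres are $O(\epsilon^{100})$. The term of one centre is rotation invariant, so it equals $\sum\sigma'_m\langle u_m,v_m\rangle$ with $\sigma_m'=O(\epsilon^{-6}(C\tau)^{2m})$. By Lemma 3.1 it is, up to $O(\epsilon^{100})$, an integral of jet forms of order zero. Step III now yields
$$\langle V_1v,GV_1u\rangle=F_2(u,v)+O(\epsilon^{100}),\tag{4.4}$$
where $F_2=O(\epsilon^{-7})$ is a sum of jet forms of order $k_1$ at the outer points.

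*Step VI. Assembly.* Place a small gate, with potential $V^{(i)}$, at each inner and outer point. These points are at distance at least $c\tau^2$ from each other and from $\operatorname{supp}V_1$. Let
$$V=\epsilon^{20}V_1+\sum V^{(i)},\qquad u^0=(I+\epsilon^{20}GV_1)^{-1}u=u-\epsilon^{20}GV_1u+O(\epsilon^{34}).$$
By (3.1) and (4.1), $GT_{V^{(i)}}u^0=O(\epsilon^{150})$ on the rest of $\operatorname{supp}V$. Consequently
$$\tilde u=u^0-\sum GT_{V^{(i)}}u^0+O(\epsilon^{150}).$$
It follows that any sum $F_*$ of jet forms of order $k_1$ and norm $O(1)$ at our points is realized by an element $W\in\mathcal W$, in the sense that
$$|W|=O(\epsilon^{-2}),\qquad\int W\tilde u\tilde v=F_*(u^0,v^0)+O(\epsilon^{100}).\tag{4.5}$$
By (4.1), such an $F_*$ is $O(\epsilon^{-1})$ on solutions bounded in the small balls.

Let $F'$ represent $Q-Q'$ as in Step III. By (4.3),
$$(F'-\epsilon^{-20}F)(u^0,v^0)=Q(u,v)+O(\tau^{2k+1}+\epsilon^{13}).$$
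The error is less than $\frac14$ for small $\tau_0$, and all choices are linear in $Q$. So the differential at $0$ of the map $W\mapsto T_{V+W}|_{\mathcal S_n}$ has a right inverse of norm $O(\epsilon^{-22})$.

By (4.4), $T_V=-\epsilon^{40}F_2+O(\epsilon^{51})$ on $\mathcal S_n$. Add the element of $\mathcal W$, of size $O(\epsilon^{31})$, which realizes $\epsilon^{40}F_2$. This leaves a scattering form of size $O(\epsilon^{49})$. Since $49>2\cdot22$, Newton's method removes it by a correction of size $O(\epsilon^{27})$. ∎

**Lemma 4.3.** *For each $n\ge K$ and all $\tau\le\tau(n)$, the ball $B$ carries a gate of order $n$ and cost $\epsilon^{-40}$.*

*Proof.* Repeat the last proof with $k=0$ and $V_1=V_0$, letting all constants depend on $n$. Choose the nets so fine that point values suffice in Steps I and IV. In Step III use Lagrange interpolation with $D$ nodes.

In Step IV take $L=I$. The jet forms are then $t_iu(x_i)v(x_i)$, and by (4.2) their cross term is
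$$\sum t_i\big(v(c)Zu(x_i)+u(c)Zv(x_i)\big)+O(\tau).$$
So (4.3) holds for suitable $t_i$. In Step V only the rotation-invariant term occurs.

Finally, replace each small gate by the zero potential, together with the span of one bump of radius $\tau^3$. Choose this bump with integral one and vanishing moments of orders $1,\dots,D$. This gives (4.5). ∎

### 4.2. Proof of Theorem 4.1

Start from $(n_0,\tau_0)$ with $n_0=n$. Define $n_{i+1}=n_i'$, and define $\tau_{i+1}$ by $\epsilon_{i+1}=\epsilon_i^{1/40}$. Stop at the first level $I$ with $n_I\le n_*$, where $n_*$ is large depending on $j$. Then $n_I\ge n_*/K$, and
$$\tau_i^K\le\tau_{i+1}\le\tau_i^{40},\qquad\varrho_i=\tau_{i+1}^{16000A},\qquad\epsilon_i\le\epsilon_I\le e^{-\sqrt n}.$$
The last bound holds because $n_i^{-1/2}\log(1/\epsilon_i)$ does not decrease. Since $\tau_I\to0$ as $n\to\infty$, Lemma 4.3 applies at level $I$. We then apply Lemma 4.2 at the levels $I-1,\dots,0$.

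The balls of level $i$ have radius at least $\tau_i^C$. In the original units, the shells of level $i$ therefore have $C^j$ norm at most
$$C_j\,\epsilon_i^{16}\big(\tau_i^{-C}n_i^3e^{\sqrt{n_i}}\big)^{j+2}\le\epsilon_i ,$$
provided $n_*$ is large. The space $\mathcal W$ is spanned by disjoint bumps of level $I$. On it, passing from the supremum norm at any level to the original $C^j$ norm costs at most $\epsilon_I^{-1}$. This proves the bounds of the theorem. It also verifies the smallness hypothesis of Lemma 4.2 at each level.

To prove sparseness, fix a level $i$. There are at most $J^i$ balls of this level. After enlargement by the factor $\varrho_{i-1}^{-1/2}$ they remain disjoint and away from the earlier shells. Their contribution to the sum is at most $J^i(2\varrho_{i-1}^{1/2})^\gamma$, which is small for large $i$. For this fixed $i$, the earlier shells consist of polynomially many bumps. Each of them can be enlarged by a factor $e^{c_i\sqrt n}$ while staying exponentially small, so their contribution tends to zero.

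To prove thinness, note that $\mathcal C$ has dimension less than $2/3$. For fixed $R$ and large $n$, the shells of a ball of radius $s\ge R$ are covered by $C(s/R)^{d-1/3}$ balls of radius $R$. Sum over the levels whose radius is at least $R$, and use one ball of radius $R$ for each ball of the next level. Since $J\varrho_i^{d-1/3}\le\frac12$, the total is at most $CR^{1/3-d}$. ∎

### 4.3. Gates for a given space of solutions

**Corollary 4.4.** *For each $N\ge5$ there are arbitrarily large numbers $a$, and corresponding $c_a>0$, with the following property. Fix $j$ and finitely many balls, called obstacles, whose radii satisfy $\sum R_i^{1/3}\le c_a$. Let $n$ be large and $\varepsilon=e^{-an}$. Let $\mathcal U$ be a space of solutions satisfying $|u|_{2B}\le e^n|u|_B$. Then there are $V$ and $\mathcal W$, with sparse support in $B$ avoiding the obstacles, such that $\|V\|_{C^j}\le e^{-n^{0.4}}$ and:*

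1. *$|T_V(u,v)|\le\varepsilon^N|u|_{2B}|v|_{2B}$ for all solutions in $2B$;*
2. *every form $Q$ on $\mathcal U$ equals $\int W_Q\tilde u\tilde v$, where $W_Q\in\mathcal W$ and $\|W_Q\|_{C^j}\le\varepsilon^{-1}\|Q\|$;*
3. *if $\|Q\|\le\varepsilon^3$, then $T_{V+W}=Q$ on $\mathcal U$ for some $W\in\mathcal W$ with $\|W\|_{C^j}\le\varepsilon$.*

*Proof.* Take a gate of order $Mn$ in a ball $B'$ of small radius $\theta$. Move it by an isometry $\gamma_z$ with random $z$, $|z|<\frac14$. By thinness it meets an obstacle with probability at most $C_\theta\sum R_i^{1/3}$. So it can be placed as required.

For $u\in\mathcal U$, (3.4) gives $|u|_{B'}\ge\theta^{C'n}|u|_{2B}$. For every solution, $|u-\Pi_{Mn}u|_{B'}\le(C\theta)^{Mn}|u|_{2B}$. Choose $M\ge10C'N$, then $\theta\le e^{-C_0M}$ small, and put $\varepsilon=\theta^{5C'n}$. This gives (1).

Transfer $Q$ to $\Pi_{Mn}\mathcal U$ and extend it to $\mathcal S_{Mn}$, which costs a power of $n$. Theorem 4.1 realizes it with cost $\theta^{-4C'n}$, and with relative error less than $\frac12$ on $\mathcal U$. Iteration gives (2), and Newton's method gives (3). ∎

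## 5. Cloaking of the earlier perturbations

We return to the units of $\mathbb S$, fix $j$, and let $l\to\infty$.

### 5.1. One ball

**Lemma 5.1.** *There are $\gamma\in(0,\frac13)$ and $c_0>0$ with the following property. Let $C_*$ be given, and let $\mu=(R+r/R)^\gamma$ be small enough depending on $C_*$. Let $p\in C_0^\infty(B(x,r))$ satisfy $\|p\|_{C^1}<\frac12$. Fix finitely many obstacles, with radii $2R'$ satisfying $\sum(R'/r)^{1/3}<c_0$.*

*Then for large $l$ there are a potential $V$ supported in $B(x,R/4)$ and an $l^{-2}$-separated set $X\subset B(x,2r)\setminus B(x,\frac32r)$ such that*
$$\|V+\lambda_lp\|_{C^j}\to0,\qquad\|T_V\|_{L^2\to L^2}\preceq1,\qquad\#X\le C(\mu l)^{d-1},$$
*and, for all solutions in $B'=B(x,R/2)$,*
$$|T_V(u,v)|\le\Big(e^{C\mu l}\max_X|\tilde u|+e^{-C_*l}|u|_{B'}\Big)|v|_{B'}.\tag{5.1}$$
*The set $\operatorname{supp}V\setminus B(x,r)$ is sparse and lies outside $B(x,3r)$. This set and $X$ avoid the obstacles.*

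*Proof. Step I. A bound for $T_V$.* Take $\chi\in C_0^\infty(B(x,r))$ equal to $1$ on $\operatorname{supp}p$, and put $V_0=-\lambda_lp+t\chi^2$. Taking imaginary parts shows that $I+GV_0$ is invertible for non-real $t$. Hence it is invertible for some $t_0\in[0,1/l]$.

The compact self-adjoint operators $M_t=\chi(I+GV_0)^{-1}G\chi$ satisfy
$$M_t=M_{t_0}\big(I+(t-t_0)M_{t_0}\big)^{-1}.$$
Since $\|M_{t_0}f\|_{H^2}\preceq\|f\|+\|M_{t_0}f\|$, only polynomially many eigenvalues of $M_{t_0}$ exceed $\frac12$ in modulus. So we can fix $t\in[0,1/l]$ with $\|M_t\|\preceq1$. Then $\|T_{V_0}\|\preceq1$. All potentials added below are $O(l^{-\infty})$, so this bound persists.

*Step II. The set $X$.* Let $n_0=\lceil\mu l\rceil$, so that $lR\le n_0/10$. By (3.1) and (3.3),
$$|u|_{B(x,4r)}\le e^{Cn_0}|\tilde u|_F\qquad(u\in\mathcal S_{n_0})$$
for any set $F$ filling half of the annulus in the statement. Fix a compact set which fills three quarters of this annulus and avoids the obstacles. Among its $l^{-2}$-separated subsets with $\dim\mathcal S_{n_0}$ points, let $X$ maximize the modulus of the determinant of the map $\Gamma_0:u\mapsto\tilde u|_X$ on $\mathcal S_{n_0}$.

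By maximality, the Lagrange functions are bounded by $1$ on this compact set outside the $l^{-2}$-neighbourhood of $X$. Hence $\|\Gamma_0^{-1}\|\le e^{Cn_0}$. We may therefore write $T_{V_0}=\Gamma_0^*M\Gamma_0$ on $\mathcal S_{n_0}$, with $\|M\|\le e^{Cn_0}$.

*Step III. Repeated squaring of the error.* Let $\Lambda=\Lambda(d)$ be large, $n_i=2^in_0$ and $s_i=\Lambda^{2+8i}r$. We construct potentials $V_i$ supported in $B(x,s_i)$. Define $\Gamma_iu=\tilde u|_X$ using $V_i$, and put $\mathcal E_i=T_{V_i}-\Gamma_i^*M\Gamma_i$. We require that
$$|\mathcal E_i(u,v)|\le\Lambda^{-n_i}|u|_{B(x,s_i)}|v|_{B(x,s_i)}.\tag{5.2}$$
For $i=0$ this follows from (3.1), since $\mathcal E_0$ vanishes on $\mathcal S_{n_0}\times\mathcal S_{n_0}$.

Given $V_i$, take a ball of radius $\frac14\Lambda^4s_i$ centred at distance $\Lambda^4s_i$ from $x$. Let $\mathcal U$ be spanned by the regular and singular multipoles about $x$ of degree at most $n_i$. On $\mathcal U$ define
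$$Q(u,v)=-\mathcal E_i(u^{\rm reg},v^{\rm reg}),$$
where $u^{\rm reg}$ is the regular part of $u$. By Section 3.2, Corollary 4.4 applies with $n=Cn_i$, and $\|Q\|\le e^{Cn_i}\Lambda^{-n_i}$. Fix $N=5$ and $a=a(d)$ there. For large $\Lambda$, part (3) provides a potential $V'$ with $T_{V'}=Q$ on $\mathcal U$. Put $V_{i+1}=V_i+V'$.

Consider a solution bounded by $1$ between the radii $2s_i$ and $s_{i+1}$. By the maximum principle for the radial equations, its part of degree greater than $n_i$ is $\preceq\Lambda^{-3n_i}$ on $\operatorname{supp}V'$. In the rest of this step we neglect errors of this size.

With this convention, $T_{V'}=-\mathcal E_i$ on solutions in $B(x,s_{i+1})$. Moreover, $T_{V'}$ vanishes when one argument is the field of a source in $B(x,s_i)$, since such a field has no regular part. Let $\tilde u_i=u-GT_{V_i}u$. It follows that $GT_{V'}\tilde u_i$ vanishes in $B(x,s_i)$, so that $\tilde u_{i+1}=\tilde u_i-GT_{V'}\tilde u_i$. Hence $\Gamma_{i+1}=\Gamma_i$ and $T_{V_{i+1}}=T_{V_i}-\mathcal E_i$. Restoring the errors, we get $\|\mathcal E_{i+1}\|\preceq e^{Cn_0}\Lambda^{-3n_i}$, which gives (5.2) for $i+1$.

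Stop at the last $i$ with $s_i\le R/4$. If $2\gamma=\log2/(8\log\Lambda)$, then $n_i\ge c(R/r)^{2\gamma}\mu l\ge cl/\mu\ge C_*l$. Now (5.2) implies (5.1). ∎

### 5.2. Admissible perturbations

Let $\sigma,\delta_0>0$. We call a smooth function $p$ on $\mathbb S$ *admissible* if $\|p\|_{C^1}<\frac12$ and there is a finite ordered list of concentric pairs of balls $D_i=B(x_i,r_i)\subset B_i=B(x_i,R_i)$ such that:

- (a) $\operatorname{supp}p\subset\bigcup D_i$, and all $B_i$ are at distance more than $\sigma/2$ from the south pole;
- (b) $B_{i'}\cap\overline{D_i}=\varnothing$ for $i'>i$;
- (c) for each $i$, the sum of $(R_{i'}/r_i)^{1/3}$ over those $i'>i$ with $B_{i'}\cap B_i\ne\varnothing$ is less than $c_0$;
- (d) $\sum\mu_i<\delta_0$, where $\mu_i=(R_i+r_i/R_i)^\gamma$.

Consider a smooth function which tends to zero in $C^1$. Suppose that its support is sparse, and stays at a fixed distance from the $D_i$ and from the cap in (a). Adding it to $p$ eventually preserves admissibility: append the new balls to the list.

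**Proposition 5.2.** *For each $N\ge10$ there are arbitrarily large $a$ such that the following holds with $\varepsilon=e^{-al}$, provided $\delta_0$ is small enough. For admissible $p$ and large $l$ there are a potential $V$ with $\|V+\lambda_lp\|_{C^j}\to0$, an operator $\mathcal D$ on $L^2(\mathbb S)$ with $\|\mathcal D^{\pm1}\|\preceq1$, and a subspace $\mathcal H_0\subset\mathcal H$ of codimension at most $C\delta_0l^{d-1}$, such that:*

1. *$\|(P+V)\mathcal Du\|\le\varepsilon^N\|u\|$ for $u\in\mathcal H_0$;*
2. *if $\|(P+V)y\|\le\varepsilon^{10}\|y\|$, then $\operatorname{dist}(y,\mathcal D\mathcal H)\le\varepsilon^3\|y\|$;*
3. *every form $Q$ on $\mathcal H$ equals $\int W_Q\,\mathcal Du\,\mathcal Dv$, with $\|W_Q\|_{C^j}\le\varepsilon^{-1}\|Q\|$, where $\mathcal H$ carries the $L^2$ norm;*
4. *$V=0$ and $\mathcal Du=u$ outside the $B_i$ and a small fixed ball $B_0$ about the north pole.*

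*Outside the $D_i$, the supports of $V$ and of all $W_Q$ lie in a sparse subset of $\bigcup_{i\ge0}\frac12B_i$, at a fixed distance from the $D_i$.*

*Proof. Step I. Dressing.* Let $U$ be a potential supported in $\frac14B$ with $\|T_U\|\preceq1$, where $B$ has radius at least $l^{-3}$. Take a standard cut-off $\chi\in C_0^\infty(B)$ equal to $1$ on $\frac34B$. The *dressing* $\mathcal D_U=I-\chi GT_U$ has inverse $I+\chi GU$, and
$$(P+U)\mathcal D_Uu=Pu-[P,\chi]GT_Uu .\tag{5.3}$$
A potential supported outside $B$ can be added to the operators on both sides.

The last term of (5.3) vanishes in $\frac34B$. So if either of the other two terms has norm $\delta$ there, then $u$ differs in $\frac34B$ from a solution $u^0$ by $\preceq\delta$. Up to an error $\preceq\delta$, the values of the last term are then of the form $T_U(u^0,v)$, where $v$ is a solution with $|v|_{B/2}\preceq1$.

*Step II. The potential.* Apply Corollary 4.4 to $\mathcal H$ in $\frac14B_0$, with $n=Cl$, with $2N+2$ in place of $N$, and with the obstacles $2B_i$. Call the resulting potential $V_0$. We take for $\varepsilon$ the square of the number given there. This absorbs the factor $e^{Cl}$ between the norms on $\mathcal H$, and gives $|T_{V_0}|\le\varepsilon^{N+1}$.

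For $i\ge1$ let $V_i$ and $X_i$ be given by Lemma 5.1 for $p|_{D_i}$, with $e^{-C_*l}=\varepsilon^{N+1}$. As obstacles take the doubles of the later balls that meet $B_i$. Then each $B_i$ avoids the supports of all earlier $V_{i'}$, and a neighbourhood of all earlier $X_{i'}$.

For $x\in X=\bigcup X_i$ let $\chi_x$ be the cut-off of $B(x,l^{-3})$, and put
$$k_x=-[P,\chi_x]G(\cdot,x),\qquad\Gamma u=\big(\langle k_x,u\rangle\big)_{x\in X}.$$
For a solution in $B(x,l^{-3})$ we have $\langle k_x,u\rangle=u(x)$.

Let $P'=P+\sum_{i\ge0}V_i$. Let $\mathcal D'$ be the product of the dressings of $V_0,V_1,\dots$ in $B_0,B_1,\dots$, applied in this order. Later dressings do not alter the function near $X_i$. Apply (5.3) and (5.1) successively, in the given order or in reverse. By (d), the product of the factors $e^{C\mu_il}$ is at most $e^{l/2}$. We obtain, for $y=\mathcal D'u$,
$$\begin{aligned}\|P'y\|&\le e^l\big(\|Pu\|+|\Gamma y|+\varepsilon^{N+1}\|u\|\big),\\ \|Pu\|&\le e^l\big(\|P'y\|+|\Gamma y|+\varepsilon^{N+1}\|y\|\big).\end{aligned}\tag{5.4}$$

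*Step III. Making $\Gamma y$ small.* We use spectral averaging, cf. [SW]. Put $P_s=P'+s\Gamma^*\Gamma$ and $\delta=\varepsilon^{10}$. By interlacing of the eigenvalues,
$$\int_0^{e^{-l}}\delta\,\|\Gamma(P_s+i\delta)^{-1}\|_{\rm HS}^2\,ds=\operatorname{tr}\Big[\arctan\frac{P_s}\delta\Big]_{s=0}^{s=e^{-l}}\le\pi\,\#X .$$
So we can fix $s\in[0,e^{-l}]$ with
$$\|\Gamma(P_s+i\delta)^{-1}\|\preceq e^{l/2}\delta^{-1/2}.\tag{5.5}$$

For each $x\in X$ apply Corollary 4.4(3) in the ball of radius $e^{-l^{0.1}}$ about $x$, with $\mathcal U=\mathcal S_m$, $m=\lceil l^{0.95}\rceil$, and $Q=s\,u(x)v(x)$. The resulting potentials tend to zero in $C^j$, and their union has sparse support. By (3.1), their scattering forms equal $s\,u(x)v(x)+O(e^{-l^{1.04}})$ on bounded solutions in $B(x,\frac12l^{-3})$.

Let $V$ be the sum of these potentials and of all $V_i$. Let $\mathcal D''$ be the product of their dressings in the disjoint balls $B(x,l^{-3})$. By Step I, each of the two norms $\|(P+V)\mathcal D''y\|$ and $\|P_sy\|$ is $\preceq$ the other plus $e^{-l^{1.04}}\|y\|$.

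Put $\mathcal D=\mathcal D''\mathcal D'$ and $\mathcal H_0=\{u\in\mathcal H:\Gamma\mathcal D'u=0\}$. Then (1) follows from the first line of (5.4), and (3), (4) hold by construction.

For (2), let $\|y\|=1$ and $y=\mathcal D''y'$. Then $\|P_sy'\|\preceq\delta$, and (5.5) gives $|\Gamma y'|\preceq e^{l/2}\varepsilon^5$. By the second line of (5.4), $\|P\mathcal D^{-1}y\|\le\varepsilon^4$. The non-zero eigenvalues of $P$ exceed $1$ in modulus, so (2) follows. ∎

## 6. Prescribing the boundary condition

In this section $r$ is the distance to the south pole, and degrees refer to this pole. Degrees up to $l/100$ are called *low*. The constants $C_1,C_2,\dots$ depend only on $d$. We assume that $a$ is so large that each factor $e^{Cl}$ below is at most $\varepsilon^{-1}$.

Let $\mathcal K\subset L^2(\mathbb S)$ consist of the functions whose low part vanishes for $r<\sigma/4$. Let $S^*$ be the operator $P+V$ in $\mathcal K$, with no boundary condition on the low part at $r=\sigma/4$. Denote by $\mathbf c(y)\in\mathfrak C$ the Cauchy data of the low part there. The restriction $S$ of $S^*$ to $\mathbf c(y)=0$ is closed and symmetric, with adjoint $S^*$.

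Green's formula makes $\mathfrak C$ a symplectic space. We give it the natural Euclidean structure, in which the orthogonal complement of a Lagrangian subspace is Lagrangian.

Let $\mathcal F_0$ consist of the elements of $\mathcal H_0$ which contain only degrees greater than $l/2$. Put $\mathcal F=\mathcal D\mathcal F_0\subset\operatorname{dom}S$, and let $\Pi$ be the orthogonal projection onto $\mathcal F$.

**Lemma 6.1.** *There is $C_2$ such that the following holds if $\sigma^l=\varepsilon^{C_2}$, $N\ge C_2$, and $\delta_0$ is small. For large $l$ there is a potential $U$ with $\|U\|_{C^j}\le2\varepsilon^{-1}$ and $\Pi U\Pi=0$, such that*
$$\|y\|\le\varepsilon^{-C}\big(\|S^*y\|+\|\Pi Uy\|\big),\qquad y\in\operatorname{dom}S^*,\quad y\perp\mathcal F .\tag{6.1}$$
*It is the sum of some $W_Q$ and of a function with sparse support in $\{\sigma\le r\le2\sigma\}\setminus\bigcup2B_i$.*

*Proof.* Let $\mathcal Y\subset\mathcal F^\perp$ be spanned by the singular vectors of $S^*|_{\mathcal F^\perp}$ with singular values at most $\varepsilon^{C_2}$. It suffices to bound $\|\Pi Uy\|$ from below on the unit sphere of $\mathcal Y$.

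Put $h=\dim\mathcal H$. The elements of $\mathcal H$ of degree at most $\beta l$ form a space of dimension $(\beta^{d-1}+o(1))h$. By Proposition 5.2(2), the elements of $\mathcal Y\oplus\mathcal F$ with zero Cauchy data form a space of dimension at most $h$. Let $\mathcal F_1\subset\mathcal F_0$ consist of the elements of degree at most $0.95l$. For small $\delta_0$ we get
$$\dim\mathcal Y\le1.1\cdot2^{1-d}h,\qquad\dim\mathcal F_1\ge2.5\cdot2^{1-d}h,\qquad\dim\mathcal F_0\ge0.7h.\tag{6.2}$$

Let $Q_0$ be the off-diagonal form on $(\mathcal H\ominus\mathcal F_0)\oplus\mathcal F_0$ given by an isometric embedding of the first summand into the second.

Fix finitely many disjoint closed coordinate cubes which fill half of the annulus $\sigma<r<2\sigma$ and avoid the closures of the balls $2B_i$. At the points $q$ of an $l^{-3}$-grid in these cubes place bumps $U_q\ge0$ of mass one and radius $e^{-\sqrt l}$. By (3.1), the form of $U_q$ on $\mathcal F_0$ has norm at most $e^{Cl}\sigma^l$. Let $W_q$ realize the same form by Proposition 5.2(3), so that $\|W_q\|_{C^j}\le\varepsilon^{-2}\sigma^l$. Put
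$$U=W_{Q_0}+\varepsilon^2\sum_q\xi_q(U_q-W_q),$$
with independent standard Gaussian variables $\xi_q$. Then $\Pi U\Pi=0$. With probability tending to one, the random part has $C^j$ norm at most $\varepsilon$.

Let $y\in\mathcal Y$ be a unit vector, and let $\mathcal A=\{\sigma/3<r<3\sigma\}$.

*Case 1: $\|y\|_{\mathcal A}\le\varepsilon^{12}$.* By Gronwall's inequality, the low part of $y$ is $O(\varepsilon^{11})$ in $H^2$ for $\sigma/4<r<\sigma/2$. Cut it off there and apply Proposition 5.2(2). We find $y=\mathcal Du+O(\varepsilon^3)$ with $u\in\mathcal H$. Since $y\perp\mathcal F$, we have $\operatorname{dist}(u,\mathcal F_0)\ge l^{-C}$. The choice of $Q_0$ now gives $\|\Pi Uy\|\ge l^{-C}$.

*Case 2: $\|y\|_{\mathcal A}>\varepsilon^{12}$.* Apply (3.3) in units of $\sigma$. It gives $C_1$ such that $|y|\ge\varepsilon^{C_1}$ on nine tenths of the annulus $\sigma<r<2\sigma$, provided $C_2\ge C_1$. Likewise, a unit vector $u\in\mathcal F_1$ satisfies $|u|\ge e^{-Cl}\sigma^{0.95l}$ on nine tenths of this annulus. Choose
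$$C_2=20(C_1+5).$$
Then $|uy|\ge\varepsilon^{C_2-4}$ on a fixed fraction of the cubes.

Near the cubes $y$ differs from a solution by $\preceq\varepsilon^{C_2}$ in $L^2$. So on each cube $uy$ is, with the same accuracy, a polynomial of degree $O(l)$. Markov's inequality gives $\max_q|\int U_quy|\ge\varepsilon^{C_2-3}$. On the other hand, $|\int W_q\,\mathcal Du\,y|\preceq\varepsilon^{C_2-2}$. Therefore the Gaussian functional $u\mapsto\langle Uy,\mathcal Du\rangle$ on $\mathcal F_1$ has covariance at least $\varepsilon^{2C_2}$.

Put $C_3=2C_2+4$. The norm of this functional is less than $\varepsilon^{C_3}$ with probability at most $(C\varepsilon^{C_3-C_2})^{\dim\mathcal F_1}$. The vectors of Case 2 have an $\varepsilon^{C_3+2}$-net with at most $(3\varepsilon^{-C_3-2})^{\dim\mathcal Y}$ elements. By (6.2), the product of these two numbers tends to zero. Since $|U|\le2\varepsilon^{-1}$, the lower bound passes from the net to all vectors of Case 2. ∎

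**Proposition 6.2.** *There are $C_4$ and $N$, depending only on $d$, such that the following holds with $t=\varepsilon^{C_4}$. Let $p$ be admissible, let $l$ be large, and let $\mathcal L\subset\mathfrak C$ be any Lagrangian subspace. Then there are an admissible $p_1$ with $\|p_1-p\|_{C^j}\le l^{-2}$ and a number $\zeta\in[0,t^3]$ such that the operator $S_1=P-\lambda_lp_1-\zeta(1+p_1)$ on $\operatorname{dom}S^*$ satisfies*
$$\|y\|\le t^{-2}|\mathbf c(y)|+t^{-4}\|S_1y\|,\qquad\operatorname{dist}(\mathbf c(y),\mathcal L)\le t^{1/2}|\mathbf c(y)|+t^{-2}\|S_1y\|.\tag{6.3}$$

*Proof.* Call a quantity *moderate* if it is at most $\varepsilon^{-C}$, and *negligible* if it is at most $\varepsilon^{N-C}$, with $C=C(d)$. The operators $S\Pi$ and $\Pi S$ are negligible. By duality from (6.1), the map
$$\operatorname{dom}S\oplus\mathcal F\ni(z,\phi)\mapsto(I-\Pi)Sz+U\phi\in\mathcal F^\perp\tag{6.4}$$
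has a right inverse of moderate norm.

For $b\in\mathcal L$ take a low function supported in $r<\sigma/2$ with Cauchy data $b$. Its image under $S^*$ is orthogonal to $\mathcal F$. Correcting it by (6.4), we obtain moderate linear maps $b\mapsto y_b$ and $b\mapsto\phi_b\in\mathcal F$ such that
$$\mathbf c(y_b)=b,\qquad S^*y_b+U\phi_b\ \text{ is negligible}.$$

We can also arrange that $\|\phi_b\|\ge|b|$. Indeed, by (6.2) the space $\{\phi\in\mathcal F:U\phi\perp\mathcal Y\}$ has dimension larger than $\dim\mathcal L$. For $\phi$ in this space, the equation $(I-\Pi)Sz=-U\phi$ has a moderate solution. So we may add to $\phi_b$ a moderate multiple of an isometric embedding into this space, and add the corresponding $z$ to $y_b$.

Since $\mathcal L$ is Lagrangian, $\langle y_b,S^*y_{b'}\rangle$ is symmetric in $b,b'$. Hence so is $\langle Uy_b,\phi_{b'}\rangle$, up to a negligible error. By Proposition 5.2(3) there is therefore a moderate potential $W$ for which $\Pi(Uy_b+W\phi_b)$ is negligible. Using (6.4) again, we find moderate $z_b\in\operatorname{dom}S$ and $\phi_b'\in\mathcal F$ for which $Sz_b+U\phi_b'+Uy_b+W\phi_b$ is negligible.

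Define $p_1$ and $v_b$ by
$$-\lambda_lp_1=V+tU+t^2W,\qquad v_b=t^{-1}\phi_b+y_b+\phi_b'+tz_b .$$
By the remark in Section 5.2, $p_1$ is admissible. In $S_1v_b$ the coefficients of $t^{-1}$, $1$ and $t$ are negligible. Choose $C_4$ large, and then $N=10C_4$. For every $\zeta\in[0,t^3]$ we obtain
$$\mathbf c(v_b)=b,\qquad\|v_b\|\le t^{-1.1}|b|,\qquad\|S_1v_b\|\le t^{1.8}|b| .$$

With the boundary condition $\mathbf c(y)\in\mathcal L^\perp$, the operator $S_1$ is self-adjoint. It fails to be invertible for only polynomially many $\zeta\in[-1,1]$. So we can choose $\zeta\in[0,t^3]$ for which its inverse has norm $\preceq t^{-3}$.

Given $y$, write $\mathbf c(y)=b+b^\perp$ with $b\in\mathcal L$ and $b^\perp\in\mathcal L^\perp$. Put $f=S_1(y-v_b)$. Then $\|f\|\le\|S_1y\|+t^{1.8}|b|$ and $\|y-v_b\|\preceq t^{-3}\|f\|$, which proves the first bound. Green's formula for $y-v_b$ and $v_{b'}$, with $b'\in\mathcal L$ arbitrary, gives
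$$|b^\perp|\preceq t^{-1.1}\|f\|+t^{1.8}t^{-3}\|f\| .$$
This proves the second bound. ∎

## 7. A boundary condition which forbids Bloch waves

This section concerns the flat operator $P_0=-\Delta-\rho^2$ in $\mathbb R^d$. Degrees refer to the origin.

**Proposition 7.1.** *There are $R\in(\frac13,\frac12)$ and $K_0$ such that, for large $\rho$ and $n\ge K_0\rho$, the space of Cauchy data of degree at most $n$ on $|x|=R$ contains a Lagrangian subspace $\mathcal L_0$ with the following property. Let $|\rho_1^2-\rho^2|\le e^{-K_0\rho}$. Let $u$ be a Bloch solution of $-\Delta u=\rho_1^2u$ outside the balls of radius $\frac14$ about $\mathbb Z^d$. Then*
$$\|u\|_{R<|x|<1/2}\le e^{K_0n}\operatorname{dist}(\mathbf c_0(u),\mathcal L_0)+e^{K_0\rho}\|u_{>n}\|_{1/4<|x|<1/3}.\tag{7.1}$$
*Here $\mathbf c_0(u)$ denotes the Cauchy data of degree at most $n$, and $u_{>n}$ is the part of degree greater than $n$.*

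*Proof.* We consider periodic self-adjoint *systems*
$$\begin{pmatrix}P_0&F\\F^*&A\end{pmatrix}\quad\text{in }L^2(\mathbb R^d)\oplus\ell^2(\mathbb Z^d;\mathbb R^q),\qquad q\le C\rho^{d-1}.$$
The operator $F$ assigns sources to the variables $\alpha_{\mathbf n}\in\mathbb R^q$, and $A$ is a convolution of finite range. Call a system *good* if $F$, $A$ and the inverse of the system are bounded by $e^{C\rho}$.

Let $v$ assign compactly supported functions to the variables, periodically and with $H^2$ bound $e^{C\rho}$. The substitution $u\mapsto u-v\alpha$ preserves goodness and acts by
$$F\mapsto F-P_0v,\qquad A\mapsto A-v^*F-F^*v+v^*P_0v.\tag{7.2}$$
Our aim is a good system in which $A$ does not couple different sites, and in which the sources of the site $0$ lie in $|x|<R$ and have degree at most $K_0\rho$.

*Step I. A good system.* Let $\mathcal E_D$ be spanned by the Dirichlet eigenfunctions of the cube $\mathcal O$ with eigenvalues at most $\rho^2-1$. Let $\mathcal E_N$ be spanned by the Neumann eigenfunctions with eigenvalues at most $\rho^2+1$. The orthogonal projection of $\mathcal E_D$ to $\mathcal E_N$ is injective. So $\mathcal Z=\mathcal E_N\cap\mathcal E_D^\perp$ has dimension $\dim\mathcal E_N-\dim\mathcal E_D\le C\rho^{d-1}$.

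Consider the form $\|\nabla u\|^2-\rho^2\|u\|^2+2\rho^2\|\Pi_{\mathcal Z}u\|^2$ on $H^1(\mathcal O)$. It is at most $-\|u\|^2$ on $\mathcal E_D$. It is at least $\|u\|^2$ on the functions orthogonal to the projection of $\mathcal E_D$. By the min-max principle, no Floquet fibre has spectrum in $(-1,1)$. So the embedding $F$ of $\mathcal Z$, together with $A=-(2\rho^2)^{-1}$, is a good system. Its inverse is polynomially bounded.

*Step II. Moving the sources.* Let $f$ be supported in $|x|\le R_1$, and let $R_2>R_1$. For $m\ge C\rho$, the part of $f$ of degree greater than $m$ equals $P_0v+O(e^{-cm}\|f\|)$, with $v$ supported in $|x|<R_2$. To see this, solve the coercive Dirichlet problem in $|x|<R_2$, apply the maximum principle to the radial equations, and cut off. The constants depend on $R_1$ and $R_2$.

The remaining part of $f$ can be moved into $|x|<\frac1{10}$, modulo $P_0v$ and at cost $e^{Cm}$, by integrating the radial equations inwards and cutting off. With $m=C\rho$, (7.2) gives a good system whose sources lie in $|x|<\frac1{10}$. The range of $A$ is now some $L=L(d)$.

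*Step III. Nearest neighbours.* For $\beta\in\{0,\dots,L\}^d$ introduce variables $\alpha^\beta_{\mathbf n}$, which stand for $\alpha_{\mathbf n+\beta}$, with $\alpha^0=\alpha$. In these variables the form of $A$ is a sum of one-site terms. For each $\beta\ne0$ choose $i$ with $\beta_i>0$, introduce multipliers $\mu^\beta_{\mathbf n}$, and add the term
$$2\sum_{\mathbf n}\big\langle\mu_{\mathbf n}^\beta,\ \alpha_{\mathbf n}^\beta-\alpha_{\mathbf n+e_i}^{\beta-e_i}\big\rangle .$$
A triangular substitution turns the new system into the direct sum of the old one and of blocks $\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$. So the new system is good. It couples different sites only through terms $2\langle A_i\alpha_{\mathbf n},\alpha_{\mathbf n+e_i}\rangle$, where $\alpha$ now denotes all the variables.

*Step IV. Removing the coupling.* Let $B_i^\pm$ be the balls of small radius $\tau$ about $(\frac12\pm2\tau)e_i$. We claim that there are linear maps $a_i^\pm:\mathbb R^q\to L^2(B_i^\pm)$ with
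$$\langle Ga_i^-\alpha,\ a_i^+\alpha'\rangle=-\langle A_i\alpha,\alpha'\rangle,$$
whose values are orthogonal to $\mathcal S_{[\rho]}$ about the respective centres. Their norms are at most $e^{C\rho}$ for large $\rho$, with $C$ independent of $\tau$.

Indeed, take as sources the regular multipoles in $B_i^-$ of degrees between $\rho$ and $C\rho$. By (3.2) and Section 3.2, applied in units of $\tau$, the map from these sources to their fields in $B_i^+$ is bounded below by $e^{-C\rho}$. By counting dimensions, there is a $q$-dimensional space of such sources whose fields are orthogonal to $\mathcal S_{[\rho]}$ in $B_i^+$. Use this space for $a_i^-$, and the corresponding fields for $a_i^+$. This proves the claim.

By (3.1), the fields $Ga_i^\pm\alpha$ are $O(e^{C\rho}\tau^\rho)$ at distances between $\frac1{20}$ and $\frac1{10}$ from $e_i/2$. Cut them off there, translate the fields of $a_i^+$ by $-e_i$, and let $v$ be the sum of all of them. Then $v^*F=0$, because the supports are disjoint. Up to $O(e^{C\rho}\tau^\rho)$, the substitution (7.2) cancels all couplings between different sites and leaves sources in $|x|\le\frac12-\tau$. For a small fixed $\tau$ these errors can be dropped without losing goodness.

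Finally, remove the degrees greater than $K_0\rho$ from the sources as in Step II, with $R_2=R=\frac12-\frac\tau2$. This creates no coupling between sites, so we have reached our aim.

*Step V. The subspace $\mathcal L_0$.* Consider the pairs $(u,\alpha)$, with $u$ of degree at most $n$, such that
$$P_0u+F\alpha=0\ \text{ in }|x|<R,\qquad F^*u+A\alpha=0 .$$
Let $\mathcal L_0$ consist of their Cauchy data. By Green's formula it is isotropic.

Write $u=u^0-GF\alpha$ with $u^0\in\mathcal S_n$. The second equation becomes $\Gamma u^0+A'\alpha=0$, where $\Gamma=F^*|_{\mathcal S_n}$ and $A'=A-F^*GF$. Its solution space has dimension $\dim\mathcal S_n+\dim(\ker\Gamma^*\cap\ker A')$. The second summand is exactly the dimension of the space of solutions with zero Cauchy data. So $\mathcal L_0$ is Lagrangian.

Now let $u$ be as in the statement. In $|x|<R$ replace its part of degree at most $n$ by a pair $(u',\alpha)$ whose data are the nearest point of $\mathcal L_0$, plus a correction which matches the Cauchy data. The $H^2$ norm of this correction is at most $n^C\operatorname{dist}(\mathbf c_0(u),\mathcal L_0)$. Cut off $u_{>n}$ in $\frac14<|x|<\frac13$.

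Apply the bound for the inverse of the system in the relevant Floquet fibre. For large $K_0$ the term containing $\rho_1^2-\rho^2$ is absorbed, and we get (7.1). ∎

## 8. Proof of the Main Theorem

### 8.1. Choice of the constants

We take $C_2$, $C_4$ and $N$ from Section 6, so that $\sigma=e^{-C_2a}$ and $t=e^{-C_4al}$. Put $\eta=\sigma^{C_5}$, where $C_5=C_5(d)\ge2$ is so large that
$$(\eta/\sigma)^{l/500}\le t^{10}.\tag{8.1}$$
Next we fix $a$ so large that $\sigma$, $\eta/\sigma$ and $\sigma\log(1/\eta)$ are as small as required below. Last we fix $\delta_0$. None of these constants depends on $p$, $j$ or $l$.

### 8.2. Opening one gap

**Proposition 8.1.** *Let $p$ be admissible and $j\ge1$. For all large $l$ there is an admissible $p_1$ with $\|p_1-p\|_{C^j}\le l^{-2}$, such that $[\lambda_l,\lambda_l+1]$ is not contained in $\sigma(H_{w_0(1+p_1)})$.*

*Proof.* The region between the sphere $r=\sigma/4$ on $\mathbb S$ and the sphere $|x|=\frac12$ is a radial neck. Put $s=\log|x|$. The neck has length $\log(\sigma/\eta)+O(1)$ in this variable. Writing $u=|x|^{1-d/2}\sum y_m(s)$ with $y_m$ of degree $m$, we turn the equation into
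$$y_m''=\big((m+\tfrac d2-1)^2-\lambda|x|^2w_0\big)y_m,\qquad|x|^2w_0\le\sigma^2 .$$

Let $n=\lceil2\sigma l\rceil$ and $\rho=\eta\sqrt{\lambda_l}$, so that $n\ge K_0\rho$. For $m\le n$, the transfer matrix through the neck is symplectic, with norm $\preceq e^{Cn\log(1/\eta)}\le e^l$. For $m>n$, the maximum principle gives
$$|y_m(s)|\le e^{-m(s-s_1)/2}|y_m(s_1)|+e^{-m(s_2-s)/2}|y_m(s_2)|,\qquad s_1\le s\le s_2.\tag{8.2}$$

Define $\mathcal L\subset\mathfrak C$ as follows. In the degrees $m\le n$ it is the transfer of $\mathcal L_0$ at the energy $\lambda_l$. In the degrees $n<m\le l/100$ it is the Dirichlet condition. Let $p_1$ and $\zeta$ be given by Proposition 6.2. We show that every Bloch solution $u$ at $\lambda=\lambda_l+\zeta$ vanishes. The estimates above extend to complex functions.

Put $M=\|u\|_{R<|x|<1/2}$. Transplant $u$ to $\mathbb S$ as in Section 2.2. Discard its low part beyond $r=\sigma/4$, and cut off the other degrees in the middle of the neck. This gives a function $y\in\operatorname{dom}S^*$. By (8.1) and (8.2),
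$$\|S_1y\|\le t^{10}(M+\|y\|).$$

Let $\mathsf d=\operatorname{dist}(\mathbf c(y),\mathcal L)$. The data of degree at most $n$ are $\preceq e^lM$. In the other low degrees the Dirichlet data are at most $\mathsf d$, so by (8.2) and the equation the Neumann data are $\preceq\mathsf d+M$. Thus $|\mathbf c(y)|\preceq e^lM+\mathsf d$. Substituting these bounds into (6.3) and absorbing, we obtain
$$\mathsf d\le t^{1/3}M,\qquad\|y\|\le t^{-3}M .$$

The transfer matrices at $\lambda_l$ and at $\lambda_l+\zeta$ differ by $\preceq e^{2l}t^3$. Hence $\operatorname{dist}(\mathbf c_0(u),\mathcal L_0)\le t^{1/4}M$. By (8.2) and (8.1),
$$\|u_{>n}\|_{1/4<|x|<1/3}\preceq e^{-cn}M+\mathsf d+t^{10}\|y\|\preceq e^{-cn}M .$$
Our choice of $a$ ensures that $K_0n\le l$ and $K_0\rho\le cn/2$. Therefore (7.1) gives $M\le M/2$. So $M=0$, and $u=0$ by unique continuation. ∎

### 8.3. Proof of Theorem 2.1

The function $p^{(0)}=0$ is admissible. A point outside $\sigma(H_w)$ stays outside under any sufficiently small uniform change of $w$, since $-\Delta-\lambda w$ remains invertible.

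Apply Proposition 8.1 repeatedly, with $j=1,2,\dots$. We obtain admissible functions $p^{(j)}$, numbers $\lambda^{(j)}\ge j$, and numbers $\delta_j\in(0,1)$ such that
$$\lambda^{(j)}\notin\sigma(H_{w_0(1+p)})\quad\text{whenever}\quad\sup|p-p^{(j)}|\le\delta_j .$$
By taking $l$ large at each step we ensure that
$$\|p^{(j+1)}-p^{(j)}\|_{C^{j+1}}\le2^{-j}\min_{i\le j}\delta_i .$$

Then $p^{(j)}$ converges in $C^\infty$ to a function $p$ with $|p|\le\frac12$, supported away from the south pole. The weight $w=w_0(1+p)$ is smooth, positive and periodic, and no $\lambda^{(j)}$ belongs to $\sigma(H_w)$. Since $\sigma(H_w)$ is unbounded, it has infinitely many gaps. ∎

**Remark 8.2.** Every potential added in the construction tends to zero in $C^j$ even before division by $\lambda_l$. So we may replace $-\lambda_lp$ throughout by a potential $q$, and $\zeta(1+p_1)$ by $\zeta$. The same proof then gives arbitrarily small smooth periodic $q$ for which $H_{w_0}+q$ has infinitely many gaps. Thus the conjecture already fails for one fixed smooth principal part and a small perturbation of order zero.
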